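\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tb}{\widetilde\beta}
\newcommand{\tM}{\widetilde M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bp}{\mathbf p}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Inhomogeneous Strichartz Estimates]{Lossless inhomogeneous Strichartz estimates for non-admissible exponents and beyond the Ehrenfest time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang and Quinn proved lossless inhomogeneous Strichartz estimates at frequency $\la$ on compact manifolds with nonpositive curvature, for admissible exponents and times up to $\la^{-1}\log\la$. We extend their theorem in two directions. First, on every such manifold we obtain, up to boundary cases, the Euclidean range of exponents of Foschi and Vilela for times up to $c\la^{-1}\log\la$. Second, for almost every small conformal perturbation of class $C^k$ of a negatively curved metric, $k$ large, these estimates hold without loss up to time $\la^{-1+\delta}$. This includes the double endpoint. For smooth random metrics, $\log\la$ can be replaced by any prescribed function of size $\la^{o(1)}$.
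\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $d\ge2$, and write $P=\sqrt{-\Delta_g}$. Fix a nonzero $\beta\in C_0^\infty((1/2,2))$ and set
\[
\sigma(q)=\tfrac d2\big(\tfrac12-\tfrac1q\big).
\]
A pair $(p,q)$ is \emph{admissible} if $\frac1p=\sigma(q)$, $2\le p<\infty$ and $q<\infty$. For such pairs, Burq, G\'erard and Tzvetkov \cite{BGT} showed that the lossless estimate
\begin{equation}\label{hom}
\|e^{it\Delta_g}\beta(P/\la)f\|_{L^p_tL^q_x(M\times[0,T/\la])}\lesssim\|f\|_{L^2(M)},\qquad\la\gg1,
\end{equation}
always holds with $T=1$. When the curvature is nonpositive, Huang and Sogge \cite{HS}, refining their work with Blair \cite{BHS}, reached the Ehrenfest time $T=\log\la$. On tori one can take $T$ to be a power of $\la$; see Quinn \cite{Q}.

Our subject is the inhomogeneous equation $i\partial_tu+\Delta_gu=F$, for which the corresponding estimate is
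\begin{equation}\label{main}
\Big\|\int_0^te^{i(t-s)\Delta_g}\beta(P/\la)F(\cdot,s)\,ds\Big\|_{L^{p_1}_tL^{q_1}_x(M\times[0,T/\la])}
\lesssim\|F\|_{L^{p_2'}_tL^{q_2'}_x(M\times[0,T/\la])}.
\end{equation}
Huang and Quinn \cite[Theorem 1.1]{HQ} proved \eqref{main} in nonpositive curvature with $T=\log\la$ when both pairs are admissible. The main case there is the double endpoint $p_1=p_2=2$. We shall enlarge both the set of exponents and the time interval.

In $\R^d$, inhomogeneous estimates hold for many non-admissible pairs. Up to boundary cases, the range found by Foschi \cite{F} and Vilela \cite{V} consists of the exponents $1<p_i<\infty$, $2<q_i<\infty$ with
\begin{equation}\label{range}
\begin{gathered}
\tfrac1{p_1}+\tfrac1{p_2}=\sigma(q_1)+\sigma(q_2)\le1,\qquad \tfrac1{p_i}<2\sigma(q_i),\\
(d-2)\max(q_1,q_2)<d\min(q_1,q_2),\qquad p_i\le q_i\ \text{ if }\ \tfrac1{p_1}+\tfrac1{p_2}=1.
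\end{gathered}
\end{equation}
Our first result is that this range persists for logarithmic times.

\begin{theorem}\label{thm1}
Let $(M,g)$ have nonpositive sectional curvatures, and assume \eqref{range}. Then there is $c>0$ such that \eqref{main} holds with $T=c\log\la$ for $\la\gg1$.
\end{theorem}

Any two admissible pairs satisfy \eqref{range}. For these the value of $c$ is immaterial, as one sees by subdividing the interval and using \eqref{hom}. Thus Theorem~\ref{thm1} contains the theorem of Huang and Quinn.

The abstract theorem of \cite{F} cannot be applied here, because the dispersive estimate is false for $t\gg\la^{-1}$. Indeed, testing on a Littlewood--Paley kernel and using conservation of mass gives
\begin{equation}\label{lower}
\|e^{it\Delta_g}\beta(P/\la)\|_{L^{q'}\to L^q}\gtrsim\la^{2\sigma(q)}\qquad\text{for all }t\text{ and }2\le q\le\infty,
\end{equation}
whereas the Euclidean bound is $t^{-2\sigma(q)}$. We shall see in Proposition~\ref{block} that the Euclidean bound is restored by averaging in time.

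We turn to longer intervals. As observed in \cite{HS}, an endpoint estimate with $T/\log\la\to\infty$ would improve B\'erard's sup-norm bound \cite{Be}, and it is a long-standing problem to do so for every negatively curved metric. We shall pass the Ehrenfest time for almost every metric, in the following sense.

Let $g$ be smooth and negatively curved. For $n\ge1$ fix a smooth nonnegative partition of unity $\{V_{n,j}\}_j$ such that each $V_{n,j}$ is supported in a ball of radius $2^{-n}$, every such ball meets $O(1)$ of the supports, and $\|V_{n,j}\|_{C^k}\le C_k2^{nk}$. Let $X_{n,j}$ be independent and uniformly distributed in $[-1,1]$. Given amplitudes $h_n>0$, define
\begin{equation}\label{random}
g_X=a_X^{-1}g,\qquad a_X=1+\sum_{n,j}h_nX_{n,j}V_{n,j},\qquad n(\la)=\max\{n:h_n\ge\la^{-1/2}\}.
\end{equation}
We always assume that $\sum4^nh_n$ is sufficiently small, so that every $g_X$ is negatively curved.

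\begin{theorem}\label{thm2}
Let $g$ have negative sectional curvatures, and assume \eqref{range}. There is $k_0$ with the following property. If $h_n=O(2^{-k_0n})$, then almost surely there is $\delta>0$ such that \eqref{main} holds for the metric $g_X$, with $T=2^{\delta n(\la)}$, for all $\la\gg1$.
\end{theorem}

Note that the metric $g_X$ does not depend on $\la$. Two choices of the amplitudes give the following.

\begin{corr}\label{cor}
Let $g$ have negative sectional curvatures.

\emph{(i)} Assume \eqref{range}, and let $k\ge k_0$ and $h_n=c2^{-(k+1)n}$. Then $g_X$ is of class $C^k$, and almost surely it satisfies \eqref{main} on $[0,\la^{-1+\delta}]$ for some $\delta>0$.

\emph{(ii)} Let $T(\la)=\la^{o(1)}$ be given. One can choose $h_n$ so that $g_X$ is smooth and arbitrarily close to $g$, and almost surely satisfies \eqref{main} with $T=T(\la)$ for all exponents in \eqref{range}. Moreover, almost surely, for every $\eta>0$,
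\begin{equation}\label{disp}
\big\|e^{it\Delta_{g_X}}\beta\big(\sqrt{-\Delta_{g_X}}/\la\big)\big\|_{L^1\to L^\infty}\lesssim\la^{\frac d2+\eta},\qquad\la^{-1}\le t\le T(\la)\la^{-1}.
\end{equation}
\end{corr}

By \eqref{lower}, the exponent $\frac d2$ in \eqref{disp} is optimal. We do not know whether a fixed power of $\la$ can be reached for almost every smooth metric, and our method says nothing beyond logarithmic times for a prescribed metric.

Both theorems are reduced to one kernel bound for the microlocalized propagator. As in \cite{BHS,HS,HQ}, the reduction rests on the bilinear theorem of Lee \cite{Lee}. In place of the height decompositions in those papers we use bilinear interpolation, together with a broad--narrow splitting in the spirit of Bourgain and Guth \cite{BG}.

For Theorem~\ref{thm2} we need the kernel bound at times for which there is no usable parametrix. We expand only the last $O(\log\la)$ units of time as a sum over geodesics, and regard each term as a function of the random coefficients. The Laplacian is essentially monotone in these coefficients. As a result, the Fourier variable dual to them records which small balls have been visited, and the earlier evolution cannot erase a visit. Few geodesics are compatible with a given record, so the terms are almost orthogonal. The resulting square function is estimated by exponential mixing.

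Random phases along long geodesics were used by Ingremeau and Vogel \cite{IV1,IV2}, for perturbations which depend on the frequency. See also Moy \cite{Moy} for spectral statistics of random perturbations, and Canzani and Galkowski \cite{CG} for logarithmic gains in the Weyl law for typical metrics. The record of visits is reminiscent of Zhandry's recording of quantum queries \cite{Z}.

The plan of the paper is as follows. Sections 2 and 3 contain the reduction to the kernel bound. In Section 4 we construct a parametrix for logarithmic times and prove Theorem~\ref{thm1}. Section 5 treats the square function and Section 6 the almost orthogonality. Theorem~\ref{thm2} and Corollary~\ref{cor} are proved in Section 7.

\section{Initial Reductions for the proofs of Theorems~\ref{thm1} and \ref{thm2}}

Let $dx$, $\nabla$ and $\dv$ refer to the smooth metric $g$. For a positive function $a$ put $g_a=a^{-1}g$. We replace $\Delta_{g_a}$ by
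\begin{equation}\label{La}
\cL_a=a^{-d/4}\Delta_{g_a}a^{d/4}=\dv(a\nabla\,\cdot\,)+W_a,\qquad W_a=\tfrac d4\Delta_ga-\tfrac{d^2}{16}a^{-1}|\nabla a|^2,
\end{equation}
which is real and self-adjoint on $L^2(dx)$. This changes Lebesgue norms only by constants. Write
\[
P_a=\sqrt{-\cL_a},\qquad U(t)=e^{it\cL_a/\la},\qquad \tb=\tb(P_a/\la),
\]
where the function $\tb\in C_0^\infty((1/8,8))$ is real and equals one on $[1/4,4]$.

We shall use two parameters
\[
\theta=\la^{-\e_1},\qquad\La=\la^\e,\qquad0<\e\ll\e_1<\tfrac1{100}.
\]
Call a function $a$, which may depend on $\la$, \emph{tame} if $g_a$ has nonpositive curvature and
\[
\|a-1\|_{C^2}\le c_g,\qquad\|a\|_{C^{k_1}}\lesssim1,\qquad\|a\|_{C^j}\lesssim_j\La^j\quad\text{for all }j.
\]
Here $k_1=k_1(d)$ is large and $c_g$ is small. If $g$ is negatively curved, we choose $c_g$ so that the first condition makes $g_a$ uniformly negatively curved. For Theorem~\ref{thm1} only $a=1$ is needed. In an expression $\La^C$ the exponent $C$ depends only on $(M,g)$, so such a factor is as small a power of $\la$ as we wish once $\e$ is small.

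We recall some local facts from \cite{BGT}. Dyadic multipliers such as $\tb$ are bounded on $L^q$ for $1\le q\le\infty$, and
\begin{equation}\label{local}
\|U(t)\tb^2\|_{L^1\to L^\infty}\lesssim(\la/|t|)^{d/2},\quad|t|\le10,\qquad
\|U(t)\tb f\|_{L^p_tL^q_x(M\times[0,1])}\lesssim\la^{1/p}\|f\|_2
\end{equation}
for admissible $(p,q)$. To have the range $|t|\le10$ we have multiplied $g$ by a constant, which only rescales $t$ and $\la$. These facts, and the local parametrix from which they follow, involve finitely many derivatives of the metric. We take $k_1$ large enough for them to be uniform.

We also need a standard form of non-stationary phase.

\begin{lemma}\label{nonstat}
Let $a$ be tame, $P_ae=\mu e$, $\|e\|_2=1$ and $H\gtrsim\la$. Let $b$ be supported in a chart and let $\phi$ be real. Suppose that on $\supp b$
\[
\mu\lesssim H,\quad|\partial^\alpha\nabla\phi|\lesssim H\la^{|\alpha|/4},\quad|\partial^\alpha b|\lesssim\la^{|\alpha|/4},\quad\big|\mu^2-|d\phi|_{g_a}^2\big|\gtrsim H^2.
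\]
Then $\int be^{i\phi}e\,dx=O(H^{-\infty})$.
\end{lemma}

\begin{proof}
With $b'=b/(\mu^2-|d\phi|^2_{g_a})$ we have $(\cL_a+\mu^2)(b'e^{i\phi})=(b+H^{-1}\la^{1/4}b_1)e^{i\phi}$, where $b_1$ obeys the same bounds as $b$. The left side integrates to zero against $e$. Now iterate.
\end{proof}

Say that a function of polynomial size has \emph{frequency $\approx\la$} if its $P_a$-spectrum lies in $[\la/C,C\la]$, up to an error which is $O(\la^{-\infty})$ in every $C^j$. By the lemma with linear phases, this is equivalent to the same condition on the Fourier transform in charts. So, up to the value of $C$, the notion does not depend on the tame function $a$.

Let $\sum\psi_i=1$ be a partition of unity subordinate to a finite atlas, and let $\widetilde\psi_i=1$ near $\supp\psi_i$. Let $\chi\in C_0^\infty(\R^d)$ have integer translates summing to one. In each chart define
\[
A_\nu=\widetilde\psi_i\,\chi\big(\theta^{-1}(\la^{-1}D_x-\nu)\big)\,\psi_i,\qquad\nu\in\theta\mathbb Z^d,\quad C^{-1}\le|\nu|\le C.
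\]
We suppress the index of the chart. There are $O(\theta^{-d})$ such operators, and for $C$ large
\begin{equation}\label{Anu}
\tb=\sum_\nu A_\nu\tb+O_{L^1\to L^\infty}(\la^{-\infty}),\qquad\sum_\nu\|A_\nu f\|_2^2\lesssim\|f\|_2^2.
\end{equation}
Write $A_\nu f(x)=\int K_{\nu,x}(y)f(y)\,dy$. Then $K_{\nu,x}$ has frequency $\approx\la$, and
\begin{equation}\label{Knu}
\big|\partial_y^\alpha\big(e^{i\la\nu\cdot y}K_{\nu,x}(y)\big)\big|\lesssim_{\alpha,N}(\la\theta)^{d+|\alpha|}(1+\la\theta|x-y|)^{-N}.
\end{equation}
The kernel bound on which everything rests is
\begin{equation}\label{kernel}
\sup_{\nu,x}\|U(t)K_{\nu,x}\|_{L^\infty(M)}\lesssim(\la/t)^{d/2}.
\end{equation}
Since $U(t)$ has a symmetric kernel, the left side equals $\sup_\nu\|A_\nu U(t)\|_{L^1\to L^\infty}$.

\begin{proposition}\label{crit}
Assume \eqref{range} and let $\e_1$ be sufficiently small. Let $a$ be tame, let $T\le\theta^{-1/d}$ be a power of two, and suppose that \eqref{kernel} holds for $1\le t\le T$. Then \eqref{main} holds for $g_a$, with $\tb^2$ in place of $\beta$.
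\end{proposition}

Composing with $\beta(P_a/\la')$ then gives the estimate with this cutoff, for any $\la'\in[\la/2,\la]$. We shall deduce the proposition from the following averaged dispersive estimate, whose proof is given in Section 3. Define
\[
q_0=\tfrac{2(d+3)}{d+1},\qquad B_nF(\cdot,t)=\int_0^1U(n+t-s)\tb^2F(\cdot,s)\,ds.
\]

\begin{proposition}\label{block}
Fix an integer $q_*>q_0$ and let $\e_1$ be small in terms of $d$ and $q_*$. If $a$ and $T$ are as in Proposition~\ref{crit}, then for $q_0\le q\le q_*$ and $2\le n<T$,
\begin{equation}\label{blockest}
\|B_nF\|_{L^q(M\times[0,1])}\lesssim(\la/n)^{2\sigma(q)}\|F\|_{L^{q'}(M\times[0,1])}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{crit}]
We follow Keel and Tao \cite{KT} and Foschi \cite{F}, with \eqref{blockest} in place of the dispersive estimate.

Let $(p,q)$ be admissible with $2<p\le q\le q_*$, so that $q>q_0$. By \eqref{blockest}, H\"older's inequality, duality and \eqref{local}, $B_n$ maps $L^{p'}_tL^{q'}_x$ to $L^p_tL^q_x$ with norm $O((\la/(1+|n|))^{2/p})$ for all $|n|<T$. The discrete Hardy--Littlewood--Sobolev inequality and the $TT^*$ argument give \eqref{hom} with the cutoff $\tb$. By interpolation with conservation of mass, this holds for all admissible pairs with $p>2$ and $q\le q_*$.

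Return to the original time variable, and let $I,J$ be dyadic subintervals of $[0,T/\la]$ of equal length, with $J$ preceding $I$ at a distance between $|I|$ and $2|I|$. Consider the estimate
\begin{equation}\label{whit}
\begin{gathered}
\Big\|\int_Je^{i(t-s)\cL_a}\tb^2F\,ds\Big\|_{L^{p_1}_tL^{q_1}_x(M\times I)}\lesssim|I|^\eta\|F\|_{L^{p_2'}_tL^{q_2'}_x(M\times J)},\\
\eta=\tfrac1{p_1}+\tfrac1{p_2}-\sigma(q_1)-\sigma(q_2).
\end{gathered}
\end{equation}
It holds for any two of the admissible pairs above. It also holds when all four exponents equal $q_*$. For this we use \eqref{local} if $\la|I|\le2$, and otherwise \eqref{blockest} and Young's inequality. By interpolation and H\"older's inequality in time, \eqref{whit} is therefore valid whenever there are $0<\vartheta<1$ and $2<Q_i\le q_*$ with
\begin{equation}\label{hull}
\sigma(Q_i)<\tfrac12,\qquad\tfrac1{q_i}=\tfrac\vartheta{Q_i}+\tfrac{1-\vartheta}{q_*},\qquad\tfrac1{p_i}>\vartheta\sigma(Q_i)+\tfrac{1-\vartheta}{q_*}.
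\end{equation}

Now assume \eqref{range} and, by symmetry of \eqref{hull}, that $q_1\le q_2$. In the limiting case $q_*=\infty$, $\vartheta=2/q_1$ we have $Q_1=2$ and $Q_2=2q_2/q_1$. Then \eqref{range} gives $\sigma(Q_2)<\frac12$ and $\vartheta\sigma(Q_2)=\sigma(q_2)-\sigma(q_1)<\frac1{p_2}$. So we may take $\vartheta$ slightly larger than $2/q_1$ and then $q_*$ large. We conclude that \eqref{whit} holds in a full neighborhood of the given exponents.

Decompose $\{s<t\}$ into Whitney squares $I\times J$, and let $\mathcal B_j(F,G)$ be the part of the bilinear form in \eqref{main} coming from the squares with $|I|\approx2^j$. For nearby exponents with $\frac1{p_1}+\frac1{p_2}\le1$, H\"older's inequality over the squares gives
\[
|\mathcal B_j(F,G)|\lesssim2^{j\eta}\|F\|_{L^{p_2'}_tL^{q_2'}_x}\|G\|_{L^{p_1'}_tL^{q_1'}_x}.
\]
We use the following fact \cite[\S3.13.5]{BL}, \cite[Lemma 6.1]{KT}. A bilinear map which is bounded $Y_0\times Z_0\to C_0$, $Y_0\times Z_1\to C_1$ and $Y_1\times Z_0\to C_1$ is bounded
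\[
(Y_0,Y_1)_{1/3,r}\times(Z_0,Z_1)_{1/3,r_1}\to(C_0,C_1)_{2/3,1}\qquad\text{if }\tfrac1r+\tfrac1{r_1}\ge1.
\]
We take $r=p_2'$ and $r_1=p_1'$, and let the $C_i$ be weighted $\ell^\infty$ spaces in $j$.

If $\frac1{p_1}+\frac1{p_2}<1$, define $Y_0,Z_0$ by adding a small number to each $1/p_i$, and $Y_1,Z_1$ by subtracting twice that number. The interpolation spaces are then the original ones and $\ell^1$. If $\frac1{p_1}+\frac1{p_2}=1$, vary the $1/q_i$ in the same way. We then get the spaces $L^{p_i'}_tL_x^{q_i',p_i'}$, which contain $L^{p_i'}_tL^{q_i'}_x$ because $p_i\le q_i$. In both cases $\sum_j|\mathcal B_j(F,G)|$ obeys the desired bound.
\end{proof}

\section{Proof of Proposition~\ref{block}}

We need the following special case of \cite[Theorem 1.1]{Lee}. Let $G$ be a positive definite matrix in a fixed compact set. For $i=1,2$ let $\phi_i(t,x,\eta)$ be real and sufficiently close in $C^N$ to $x\cdot\eta-t\,G\eta\cdot\eta$. Let $b_i$ be bounded in $C^N$ and supported in a fixed ball, with $\eta$-supports in two balls of radius $\frac1{10}$ whose centers are at distance one. Then for $\e'>0$, $N=N(d,\e')$ and $\mu\ge1$,
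\begin{equation}\label{lee}
\Big\|\prod_{i=1}^2\int e^{i\mu\phi_i}b_if_i(\eta)\,d\eta\Big\|_{L^{q_0/2}(\R^{d+1})}\lesssim\mu^{-\frac{2(d+1)}{q_0}+\e'}\|f_1\|_2\|f_2\|_2.
\end{equation}
Write $\nu\not\sim\nu'$ if the two indices belong to the same chart and $|\nu-\nu'|\ge C_0\theta$, where $C_0$ is large.

\begin{lemma}\label{bil}
If $\nu\not\sim\nu'$, then
\[
\|A_\nu U(t)\tb f_1\cdot A_{\nu'}U(t)\tb f_2\|_{L^{q_0/2}(M\times[0,1])}\lesssim\theta^{-C}\la^{2\sigma(q_0)-\frac1{2(d+3)}}\|f_1\|_2\|f_2\|_2.
\]
\end{lemma}

\begin{proof}
We may lose powers of $\theta$, so after a translation in time it suffices to treat the box $|t|,|x-x_0|\le\theta^4$. By \cite{BGT}, up to an acceptable error,
\[
\psi_iU(t)\tb f(x)=\la^{d/2}\int e^{i\la\varphi(t,x,\xi)}b(t,x,\xi)\widetilde f(\xi)\,d\xi,\qquad\|\widetilde f\|_2\lesssim\|f\|_2,
\]
where $\partial_t\varphi+|d_x\varphi|^2_{g_a}=0$ and $\varphi(0,x,\xi)=x\cdot\xi$. Since $\nabla_x\varphi=\xi+O(\theta^4)$, after applying $A_\nu$ we may restrict $\xi$ to an $O(\theta)$ neighborhood of $\nu$. By \eqref{Knu} and Minkowski's inequality, we may then replace $A_\nu$ by a translation by some $|z|\le\la^{-1/2}$. We do the same for $\nu'$.

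Let $G=g_a^{-1}(x_0)$ and $s=|\nu-\nu'|$, and substitute
\[
\xi=\nu+s\eta,\qquad t=\theta^3t',\qquad x=x_0+2tG\nu+\theta^3sx'.
\]
Then $(t',x')$ stays bounded. The function $\varphi-x\cdot\xi+t\,G\xi\cdot\xi$ vanishes to second order at $(t,x)=(0,x_0)$. Hence, modulo functions of $\eta$ alone and of $(t',x')$ alone, each of the two phases equals
\[
\la\theta^3s^2\big(x'\cdot\eta-t'G\eta\cdot\eta+O_{C^N}(\theta^3s^{-2})\big).
\]
As $\theta^3s^{-2}\le\theta$, we can apply \eqref{lee} with $\e'=\frac1{2(d+3)}$. It remains to note that $d-\frac{2(d+1)}{q_0}=2\sigma(q_0)-\frac1{d+3}$.
\end{proof}

Comparing each term of $\sum_\nu A_\nu u$ with the largest one in its chart gives the pointwise bound
\begin{equation}\label{bn}
\Big|\sum_\nu A_\nu u\Big|\lesssim\max_\nu|A_\nu u|+\theta^{-d}\max_{\nu\not\sim\nu'}|A_\nu u\,A_{\nu'}u|^{1/2}.
\end{equation}
We apply it to $u=B_nF$, which by \eqref{Anu} differs negligibly from the sum on the left.

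For $|t-n|\le1$, the operator $(A_\nu U(t)\tb^2)_\nu$ maps $L^1$ to $\ell^\infty L^\infty$ with norm $O((\la/n)^{d/2})$ by \eqref{kernel}. It maps $L^2$ to $\ell^2L^2$ with norm $O(1)$ by \eqref{Anu}. By interpolation, the first term in \eqref{bn} satisfies \eqref{blockest}.

For the second term consider the bilinear operator
\[
\mathcal T(F_1,F_2)=A_\nu B_nF_1\cdot A_{\nu'}B_nF_2.
\]
By \eqref{kernel}, it maps $L^1\times L^1$ to $L^\infty$ with norm $O(\la^d)=O(\la^{4\sigma(\infty)})$. On the other hand, $B_nF=U(t)\tb f$ with $\|f\|_2\lesssim\la^{\sigma(q_0)}\|F\|_{L^{q_0'}}$. This is the dual form of \eqref{local}, as the admissible partner of $q_0$ is larger than $q_0$. So Lemma~\ref{bil} bounds $\mathcal T$ from $L^{q_0'}\times L^{q_0'}$ to $L^{q_0/2}$ by $\theta^{-C}\la^{4\sigma(q_0)-\frac1{2(d+3)}}$. Complex interpolation yields
\[
\|\mathcal T(F,F)\|_{L^{q/2}}\lesssim\theta^{-C}\la^{4\sigma(q)-\frac1{q(d+1)}}\|F\|_{L^{q'}}^2.
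\]
There are $O(\theta^{-2d})$ pairs $(\nu,\nu')$. If $\e_1$ is small, the second term in \eqref{bn} therefore has $L^q$ norm $O(\theta\la^{2\sigma(q)}\|F\|_{q'})$. Since $\theta\le n^{-d}$, this proves \eqref{blockest}.

\section{Kernel Estimates for Logarithmic Times}

Let $\tM$ be the universal cover and $\Gamma$ the group of deck transformations. Fix $\zeta\in C_0^\infty(\tM)$ with $\sum_\gamma\zeta(\gamma y)=1$, and let $|x|$ be the $g$-distance from $x$ to a fixed point of $\supp\zeta$. For the metric $g_a$, let $r=r(x,y)$ be the distance on $\tM$, let $x_s$, $0\le s\le1$, be the geodesic from $y$ to $x$, and let $\Theta(x,y)\ge1$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$.

As in B\'erard \cite{Be}, we use a parametrix on $\tM$. We need it for times $L\log\la$ with $L$ arbitrarily large, as in Anantharaman \cite{An}, and this requires polynomial bounds on its coefficients. Derivatives are taken in the lifts of our finite atlas.

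\begin{lemma}\label{geo}
Let $a$ be tame and $\|v\|_{C^j}\lesssim_j\La^{j-3}$ for all $j$. Consider the metrics $g_{a+zv}$, and let $\partial$ denote derivatives in $(x,y,z)$ at $z=0$. There is an absolute constant $A$ such that for $r\le\La$ and $|\alpha|\ge1$,
\begin{equation}\label{geoest}
|\partial^\alpha x_s|\lesssim\La^{A(|\alpha|-1)},\qquad|\partial^\alpha r^2|+|\partial^\alpha\log\Theta|\lesssim\La^{A|\alpha|}.
\end{equation}
For a given $\alpha$, only $|\alpha|+10$ derivatives of $a$ and $v$ are needed.
\end{lemma}

\begin{proof}
By polarization it suffices to let $(x,y,z)$ depend linearly on one parameter $w$. Use the connection of $g_a$, and put $Y_n=D_w^{n-1}\partial_wx_s$ at $w=0$. The geodesic equation is $D_s\dot x_s=S_z(\dot x_s,\dot x_s)$, where $S_z$ is the difference of the two connections and $S_0=0$. Differentiating $n$ times gives
\[
D_s^2Y_n+\mathrm{Rm}(Y_n,\dot x_s)\dot x_s=F_n.
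\]
Nonpositive curvature gives $|Y_n|''\ge-|F_n|$ where $Y_n\ne0$, so
\[
\sup|Y_n|\le|Y_n(0)|+|Y_n(1)|+\sup|F_n|,\qquad\sup|D_sY_n|\lesssim\La^2\sup|Y_n|+\sup|F_n|.
\]
The boundary values are $O(\La^{2(n-1)})$, and $F_1=O(\La^{-2}r^2)=O(1)$.

For $n\ge2$, each term of $F_n$ contains $f\ge2$ factors whose orders add up to $n$. Here a factor is $Y_j$ or $D_sY_j$, of order $j<n$, or a $z$-derivative falling on $S_z$, of order one. The other ingredients are $\dot x_s$ and covariant derivatives of $\mathrm{Rm}$ and $S_z$, and these contribute $O(\La^{Cf})$ with $C$ absolute. By induction the term is $O(\La^{A(n-f)+(C+2)f})$, which is $O(\La^{A(n-1)})$ if $A\ge2C+4$. This proves the first bound, and the same bound for $\dot x_s$ with an extra factor $\La^2$.

The remaining bounds follow, after enlarging $A$, from $r^2=|\dot x_s|^2$ and
\[
\log\Theta(x,y)=\int_0^1\big(\tfrac12\Delta_xr^2-d\big)(x_s,y)\,\frac{ds}s,
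\]
in which the bracket vanishes identically at $s=0$.
\end{proof}

Recall the coefficients of the heat parametrix \cite{BGM}, given by $b_0=1$ and
\[
b_{n+1}(x,y)=\int_0^1s^n\big(\Theta^{1/2}\Delta_{g_a}(\Theta^{-1/2}b_n)\big)(x_s,y)\,ds.
\]
By \eqref{geoest} and the chain rule, $|\partial^\alpha b_n|\lesssim\La^{A(2n+|\alpha|)}$. For a large integer $N$, let $E_t$ be the operator on $\tM$ with kernel
\begin{equation}\label{Et}
E_t(x,y)=(a(x)a(y))^{-d/4}\Big(\frac\la{4\pi it}\Big)^{d/2}\Theta^{-1/2}e^{i\la r^2/4t}\sum_{n=0}^N(it/\la)^nb_n(x,y).
\end{equation}
For $\e$ small and $0<t,r\lesssim\log\la$, the sum is $1+O(\la^{-1/2})$. By the transport equations, $(\partial_t-i\la^{-1}\cL_a)E_t$ is $O(\la^{C_d-N/2})$ in $C^{2d}_x$ when $N\ge3d$.

\begin{lemma}\label{param}
Fix $L$ and $D$, and let $1\le t\le L\log\la$. The following hold if $N$ is large.

\emph{(i)} For $f$ supported in a fixed compact set and any fixed $R$, we have $\|E_tf\|_{L^2(|x|\le Rt)}\lesssim\|f\|_2$.

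\emph{(ii)} Let $u$ have frequency $\approx\la$ and $\|u\|_2\le\la^d$. For a large $R$, depending only on $g$ and on the frequency range of $u$,
\begin{equation}\label{sum}
U(t)u(x)=\sum_{\gamma\in\Gamma_x}E_t(\zeta u)(\gamma x)+O(\la^{-D}),\qquad\Gamma_x=\{\gamma:t/R-R\le|\gamma x|\le Rt\}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $u$ has spectrum in $[0,C_1\la]$ and $R\gg C_1$. Put $w_s=E_s(\zeta u)$ for $0<s\le t$. If $Rt\le|x|\le2Rt$, the $y$-gradient of the phase has size $\approx R\la t/s$. By Lemma~\ref{nonstat}, $w_s$ and its derivatives are $O(\la^{-\infty})$ there, uniformly in $s$.

Let $\rho$ have bounded derivatives, equal one for $|x|\le Rt$, and vanish for $|x|\ge2Rt$. Then $(\partial_s-i\la^{-1}\cL_a)(\rho w_s)=O(\la^{C_d-N/2})$ in $C^{2d}$. By stationary phase, $\rho w_s\to\zeta u$ in $C^{2d}$ as $s\to0$. The support of $\rho$ has volume $O(\la^{CRL})$, so for large $N$ the energy inequality gives $\|\rho w_t\|_2\lesssim\|u\|_2$.

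Summing over $\Gamma$ and using Duhamel's formula and Sobolev embedding on $M$, we get $U(t)u(x)=\sum_\gamma(\rho w_t)(\gamma x)+O(\la^{-D})$. If $u$ has frequency $\approx\la$, Lemma~\ref{nonstat} also removes the terms with $|\gamma x|\le t/R-R$. This proves (ii).

For (i), we may assume that $f=\zeta u$ with $\|u\|_2\lesssim\|f\|_2$, where now $\zeta$ is a cutoff with small support. By Lemma~\ref{nonstat}, the part of $u$ with spectrum above $C_1\la$, $C_1\gg R$, is negligible on $|x|\le Rt$. The energy bound, with a larger $R$, applies to the rest.
\end{proof}

Now take $u=K_{\nu,x_0}$. By \eqref{Knu}, up to $O(\la^{-\infty})$, $\zeta u$ is a sum of $O(1)$ functions $f$, each supported within $\la^{-1/2}$ of a lift $y_0$ of $x_0$ and with $\|f\|_1\lesssim1$. We have $\nabla_yr^2=-2\exp_y^{-1}x$ for the $g_a$-gradient. Integration by parts in $y$ therefore gives
\begin{equation}\label{packet}
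|E_tf(x)|\lesssim(\la/t)^{d/2}\,\Theta(x,y_0)^{-1/2}\,\mathbf 1\big\{|\exp_{y_0}^{-1}x+2t\nu^\sharp|\le t\theta^{1/2}\big\}+O(\la^{-\infty}).
\end{equation}
Here $\nu^\sharp$ is the vector dual to $\nu$, and each integration by parts gains a factor $\theta^{1/2}$.

The points $\exp_{y_0}^{-1}(\gamma x)$, $\gamma\in\Gamma_x$, are $ce^{-Ct}$-separated. So if $t\le c_0\log\la$, with $c_0$ small in terms of $g$ and $\e_1$, at most one of them satisfies the condition in \eqref{packet}. By \eqref{sum}, we have proved the following.

\begin{proposition}\label{short}
For tame $a$, the bound \eqref{kernel} holds for $1\le t\le c_0\log\la$.
\end{proposition}

Taking $a=1$ in Propositions~\ref{crit} and \ref{short} proves Theorem~\ref{thm1}.

\section{Square Function Estimate}

From now on $g$ is negatively curved. By a theorem of Liverani \cite{Li}, the geodesic flow $\phi_t$ of a negatively curved metric of class $C^{k_1}$ is exponentially mixing. That is, there is $\kappa>0$ such that, for the normalized Liouville measure and $t\ge0$,
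\begin{equation}\label{mix}
\Big|\int f_1\,(f_2\circ\phi_t)-\int f_1\int f_2\Big|\le\kappa^{-1}e^{-\kappa t}\|f_1\|_{C^1}\|f_2\|_{C^1}.
\end{equation}
We shall not need $\kappa$ to be locally uniform in the metric. Say that a tame $a$ is \emph{$\kappa$-regular} if there is $a_*\in C^{k_1}$ such that $g_{a_*}$ satisfies \eqref{mix} and
\begin{equation}\label{reg}
\|a_*-1\|_{C^2}\le c_g,\qquad\|a-a_*\|_{C^{k_1}}\lesssim\la^{-1}\La^{k_1+d+1}.
\end{equation}

\begin{proposition}\label{square}
There is $\e_2>0$, depending only on $g$ and $\e_1$, and for each $\kappa>0$ there is $L$, such that the following holds. Let $a$ be $\kappa$-regular, $t\ge c_0\log\la$, $\tau=\min(t,L\log\la)$ and $u=U(t-\tau)K_{\nu,x_0}$. Then, with $\Gamma_x$ defined as in \eqref{sum} at time $\tau$,
\begin{equation}\label{sq}
\sum_{\gamma\in\Gamma_x}|E_\tau(\zeta u)(\gamma x)|^2\lesssim\La^C\la^{d-\e_2}.
\end{equation}
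\end{proposition}

\begin{proof}
Suppose first that $t=\tau$, so that \eqref{packet} applies. The balls of radius $\La^{-A}$ about the points $\gamma x$ are disjoint, and $\Theta(\cdot,y_0)$ is constant up to a bounded factor on each. Their preimages under $\exp_{y_0}$ thus have measure $\approx\La^{-Ad}\Theta(\gamma x,y_0)^{-1}$. For the $\gamma$ which contribute, these preimages lie in a cone of length $O(t)$ and aperture $O(\theta^{1/2}+e^{-ct})$. So the left side of \eqref{sq} is $O(\La^{Ad}\la^d(\theta^{1/2}+\la^{-cc_0}))$, as required.

Now let $\tau=L\log\la$. Since $\|u\|_2^2\lesssim(\la\theta)^d$, it suffices to prove
\begin{equation}\label{bessel}
\sum_{\gamma\in\Gamma_x}|E_\tau f(\gamma x)|^2\lesssim\La^C\|f\|_2^2
\end{equation}
for $f$ supported in $\supp\zeta$. We may assume that $\|f\|_2=1$ and, at the cost of a factor $\La^C$, that $f$ is supported in a ball $B$ of radius $\La^{-A}$ about a point $y_0$. We shall compare the sum with an integral, which is controlled by Lemma~\ref{param}(i).

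\emph{Step 1: a model kernel.} Let $r_*$, $\Theta_*$ and, until the end of the proof, $\exp$ refer to $g_{a_*}$. Put
\[
E^*(x,y)=\la^{d/2}\Theta_*(x,y_0)^{-1/2}e^{i\la r_*(x,y)^2/4\tau}.
\]
Apply Lemma~\ref{geo} along the segment from $a$ to $a_*$ and use \eqref{reg}. We find that $E_\tau/E^*$ and its reciprocal have $y$-derivatives up to order $d+1$ of size $O(\La^C)$ on $2B$, for $|x|\lesssim\tau$. Expanding in a Fourier series in $y$, we can write either quotient, for $y\in B$, as $\sum_nc_n(x)e_n(y)$ with $|e_n|=1$ and $\sum_n\sup|c_n|\lesssim\La^C$.

Consequently, for any measure in $x$, the two kernels define operators on $L^2(B)$ whose norms agree up to a factor $\La^C$. It is thus enough to prove \eqref{bessel} for $E^*$. Define $\Phi(\xi)=\Theta_*(x,y_0)^{1/2}|E^*f(x)|$ for $x=\exp_{y_0}\xi$. Then Lemma~\ref{param}(i) gives, for any fixed $R'$,
\begin{equation}\label{int}
\int_{|\xi|\le R'\tau}\Phi(\xi)^2\,d\xi\lesssim\La^C.
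\end{equation}

\emph{Step 2: $\Phi$ varies slowly.} Let $b(\xi,y)=r_*(\exp_{y_0}\xi,y)-|\xi|$, so that
\[
\Phi(\xi)=\la^{d/2}\Big|\int e^{i\la(2|\xi|b+b^2)/4\tau}f(y)\,dy\Big|.
\]
For a unit vector $e$ we have $\partial_sb(se,y)=\cos\alpha_s-1$, where $\alpha_s$ is the angle subtended by $y_0$ and $y$ at $\exp_{y_0}(se)$. In negative curvature $\alpha_s\lesssim e^{-cs}$. Hence for $1\le s\le\min(|\xi|,|\xi'|)$,
\[
|b(\xi,y)-b(\xi',y)|\lesssim e^{-cs}+e^{Cs}|\xi-\xi'|.
\]
Take $s=2dc^{-1}\log\la$ and $\varrho=\la^{-C_1}$, with $C_1$ large in terms of $g$. If $L$ is large, it follows that $\Phi$ oscillates by $O(1)$ on every cube $Q$ of side $\varrho$ on which $|\xi|\approx\tau$.

\emph{Step 3: counting lattice points.} Put $\xi_\gamma=\exp_{y_0}^{-1}(\gamma x)$. We claim that for such cubes
\begin{equation}\label{count}
\sum_{\xi_\gamma\in Q}\Theta_*(\gamma x,y_0)^{-1}\lesssim|Q|.
\end{equation}
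We use the thickening argument of Margulis \cite{Ma}. Let $\varrho'=\varrho/\la$. Let $f_2\ge0$ be a bump function on $M$ equal to one on $B(x,\varrho')$. Let $f_1\ge0$ be a bump function on $TM$ equal to one on $B(y_0,\varrho')\times3Q$, in a local orthonormal frame.

If $\xi_\gamma\in Q$, $y\in B(y_0,\varrho')$ and $x'\in B(\gamma x,\varrho')$, then $\exp_y^{-1}x'\in3Q$ and $\Theta_*(x',y)\approx\Theta_*(\gamma x,y_0)$ by Lemma~\ref{geo}. Changing variables, we get
\[
\varrho'^{\,2d}\sum_{\xi_\gamma\in Q}\Theta_*(\gamma x,y_0)^{-1}\lesssim\iint f_1(y,\xi)f_2(\exp_y\xi)\,d\xi\,dy\lesssim\varrho'^{\,2d}|Q|+\la^{C_2}e^{-c\kappa\tau}.
\]
The last step is \eqref{mix}, applied for each fixed value of $|\xi|$. The constants $c$ and $C_2$ do not depend on $L$, so \eqref{count} follows if $L$ is large in terms of $\kappa$.

Combining the three steps, we conclude that
\[
\sum_{\gamma\in\Gamma_x}|E^*f(\gamma x)|^2\lesssim\sum_Q|Q|\big(\inf_Q\Phi^2+1\big)\lesssim\La^C+\tau^d.\qedhere
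\]
\end{proof}

\section{Kernel Estimate Beyond the Ehrenfest Time}

Fix a dyadic scale $\ell\ge\La^{-1}$, and let $V_1,\dots,V_m$ be our partition of unity at this scale, so that $m\lesssim\La^d$. For $\omega\in\R^m$ put
\[
a_\omega=a+\la^{-1}\sum_j\omega_jV_j,
\]
and let $U^\omega$ and $E^\omega$ be the corresponding operators.

Say that a tempered function of $\omega$ has \emph{spectrum in} a closed set $S$ if its inverse Fourier transform is supported in $S$. Thus $e^{-i\omega\cdot\bp}$ has spectrum $\{\bp\}$. Fix a Schwartz function $\chi_0$ on $\R$ with $\|\chi_0\|_2=1$ and spectrum in $[-1,1]$. We give $\omega$ the probability density $|\mathcal X|^2$, where
\[
\mathcal X(\omega)=\prod_j\La^{-d/2}\chi_0(\La^{-d}\omega_j).
\]
Let $\cQ=\{|\omega|_\infty\le\La^{d+1}\}$. For every fixed $D$,
\begin{equation}\label{tail}
\E\big[\mathbf 1_{\omega\notin\cQ}(1+|\omega|_\infty)^D\big]=O(\la^{-\infty}).
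\end{equation}

\begin{proposition}\label{long}
Let $\e$ be small in terms of $g$ and $\e_1$. For each $\kappa>0$ there is $0<\delta<1$ with the following property. If $a$ is $\kappa$-regular, $\|a-1\|_{C^2}\le c_g/2$ and $\la\gg1$, then with probability at least $1-\la^{-1}$,
\begin{equation}\label{longest}
\sup_{\nu,x_0}\|U^\omega(t)K_{\nu,x_0}\|_\infty\le(\la/t)^{d/2}\qquad\text{for }c_0\log\la\le t\le\ell^{-\delta}.
\end{equation}
\end{proposition}

For $\omega\in\cQ$ the function $a_\omega$ is tame and $\kappa$-regular. Fix $t,\nu,x_0$ and $x$, and let $\tau=\min(t,L\log\la)$ and $u_\omega=U^\omega(t-\tau)K_{\nu,x_0}$. By \eqref{sum} and \eqref{sq}, for $\omega\in\cQ$,
\begin{equation}\label{expand}
U^\omega(t)K_{\nu,x_0}(x)=\sum_{\gamma\in\Gamma_x}F_\gamma(\omega)+O(1),\qquad\sum_{\gamma\in\Gamma_x}|F_\gamma(\omega)|^2\lesssim\La^C\la^{d-\e_2},
\end{equation}
where $F_\gamma(\omega)=E^\omega_\tau(\zeta u_\omega)(\gamma x)$. The set $\Gamma_x$ does not depend on $\omega$ and has $O(\la^{CL})$ elements.

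We define the \emph{record} of the $g_a$-geodesic from $y$ to $x'$ to be the vector $\bp(x',y)$ with components
\[
\bp_j(x',y)=\frac{r(x',y)^2}{4\tau}\int_0^1(V_j/a)(x'_s)\,ds\ge0.
\]
The proposition follows from two lemmas, which we prove at the end of the section.

\begin{lemma}\label{spectrum}
For every $D$ there are functions $F^\sharp_\gamma$ on $\R^m$ such that $F_\gamma=F_\gamma^\sharp+O(\la^{-D})$ on $\cQ$, such that $|F^\sharp_\gamma(\omega)|\le(\la(1+|\omega|_\infty))^{C_D}$, and such that $F_\gamma^\sharp$ has spectrum in
\[
\{\bp(\gamma x,y):y\in\supp\zeta\}+\Sigma,\qquad\Sigma=\Big\{\bp\in[0,\infty)^m:\sum\bp_j\le Ct\Big\}.
\]
\end{lemma}

\begin{lemma}\label{few}
Let $\ell$ be small, $S\ge2$, and $\bp\in[0,\infty)^m$ with $\sum\bp_j\le S$. Then there are at most $\tau(CS)^{C+C\tau/\log(1/\ell)}$ elements $\gamma\in\Gamma_x$ for which $\bp(\gamma x,y)\le\bp$ componentwise for some $y\in\supp\zeta$. Here $C$ depends only on $g$.
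\end{lemma}

\begin{proof}[Proof of Proposition~\ref{long}]
We may assume $\ell^{-\delta}\ge c_0\log\la$, so that $\ell$ is small. Take $D$ so large that \eqref{expand} also holds for the $F_\gamma^\sharp$. Fix a large integer $n$ and consider the functions
\[
\mathcal X\,F^\sharp_{\gamma_1}\cdots F^\sharp_{\gamma_n}\in L^2(\R^m).
\]
Suppose that $\bp$ lies in the spectrum of one of them, and put $\bp'=\bp+\La^{-d}(1,\dots,1)$. All the vectors in Lemma~\ref{spectrum} are nonnegative, and $\mathcal X$ has spectrum in $[-\La^{-d},\La^{-d}]^m$. So for each $i$ we have $\bp'\ge\bp(\gamma_ix,y_i)$ for some $y_i\in\supp\zeta$. Moreover $\sum\bp'_j\le Cnt$.

By Lemma~\ref{few}, these spectra therefore overlap at most $\mathcal N^n$ times, where for $\la\gg1$
\[
\mathcal N\le t^{C+C\tau/\log(1/\ell)}\le\La^C\la^{C\delta L}.
\]
Here we used $c_0\log\la\le t\le\ell^{-\delta}\le\La$. Choose $\delta$ so that $\la^{C\delta L}\le\La$. Plancherel's theorem, \eqref{expand} and \eqref{tail} now give
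\[
\E\Big|\sum_\gamma F^\sharp_\gamma\Big|^{2n}\le\mathcal N^n\,\E\Big(\sum_\gamma|F^\sharp_\gamma|^2\Big)^n\lesssim_n\big(\La^C\la^{d-\e_2}\big)^n.
\]
If $\e$ is small, Chebyshev's inequality shows that $|U^\omega(t)K_{\nu,x_0}(x)|\le\frac12(\la/t)^{d/2}$ outside an event of probability $O_n(\la^{-n\e_2/2})$. For $\omega\in\cQ$ this quantity is Lipschitz in $(t,x_0,x)$ with constant $\la^{C}$. A union bound over $\nu$ and a net of polynomial size, with $n$ large, completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{spectrum}]
We treat $u_\omega$ and $E_\tau^\omega$ separately. Let $\Pi=\mathbf 1_{[0,C\la]}(\sqrt{-\Delta_g})$ with $C$ large. For $\omega\in\cQ$ the solution $U^\omega(s)K_{\nu,x_0}$ has frequency $\approx\la$, uniformly in $s$, so $\Pi$ fixes it up to $O(\la^{-\infty})$. By \eqref{La} and Duhamel's formula,
\[
u_\omega=e^{-i(t-\tau)(H(\omega)+w(\omega))}\Pi K_{\nu,x_0}+O(\la^{-\infty}),\qquad H(\omega)=H_0+\sum_j\omega_jH_j,
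\]
where
\[
H_0=-\la^{-1}\Pi\cL_a\Pi,\qquad H_j=-\la^{-2}\Pi\dv(V_j\nabla\,\cdot\,)\Pi,\qquad w(\omega)=\la^{-1}\Pi(W_a-W_{a_\omega})\Pi.
\]
The essential point is that $H_j\ge0$ and $\sum H_j\le C^2$. Hence for complex $\omega$ and $s\ge0$,
\begin{equation}\label{PW}
\|e^{-isH(\omega)}\|\le\exp\big(C^2s\max(0,\operatorname{Im}\omega_1,\dots,\operatorname{Im}\omega_m)\big).
\end{equation}

On $\cQ$ we have $t\|w(\omega)\|\le\la^{-1/2}$. Expanding $a_\omega^{-1}$ in a geometric series, we can replace $w$ by a polynomial in $\omega$ of bounded degree, up to any prescribed power of $\la^{-1}$. We can then truncate the Dyson series in $w$ to the same accuracy. Each remaining term is an integral of products of polynomials and of exponentials $e^{-is_iH(\omega)}$ with $s_i\ge0$ and $\sum s_i=t-\tau$. By \eqref{PW} and the Paley--Wiener--Schwartz theorem, the resulting function $u_\omega^\sharp$ has spectrum in $\Sigma$.

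Next consider the metrics $g_{a_{z\omega}}$ for $0\le z\le1$ and $\omega\in\cQ$. Since $r^2$ is the minimum of $\int_0^1a_{z\omega}^{-1}|\dot x_s|_g^2\,ds$ over paths,
\[
\partial_z(\la r^2/4\tau)\big|_{z=0}=-\omega\cdot\bp(\gamma x,y).
\]
We apply Lemma~\ref{geo} with $v=\La^{-d-4}\sum\omega_jV_j$. It shows that for $k\ge1$ the $k$-th $z$-derivatives of $r^2$, of $\log\Theta$ and of the sum in \eqref{Et} are $O(\la^{-3k/4})$. So the $k$-th derivative of the phase $\la r^2/4\tau+z\omega\cdot\bp$ is $O(\la^{-k/4})$, and that of $e^{iz\omega\cdot\bp}E^{z\omega}_\tau$ is $O(\la^{d/2-k/4})$. By Taylor's formula,
\[
E_\tau^\omega(\gamma x,y)=e^{-i\omega\cdot\bp(\gamma x,y)}Q_\gamma(\omega,y)
\]
on $\cQ$, up to any prescribed power of $\la^{-1}$, where $Q_\gamma$ is a polynomial in $\omega$ of bounded degree. We can now take
\[
F_\gamma^\sharp(\omega)=\int e^{-i\omega\cdot\bp(\gamma x,y)}Q_\gamma(\omega,y)\zeta(y)u^\sharp_\omega(y)\,dy.
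\]
The growth bound holds because all the polynomials have bounded degree and are of polynomial size on $\cQ$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{few}]
Call a geodesic \emph{allowed} if it joins a point of $\supp\zeta$ to some $\gamma x$, $\gamma\in\Gamma_x$, and its record is at most $\bp$. Its length is $\approx\tau$. Any piece of it of length $\ell$ meets $O(1)$ of the supports, and $\sum V_j=1$. So the piece meets $\supp V_j$ for some $j$ with $\bp_j\ge c\ell$. There are $O(S/\ell)$ such indices. Hence all allowed geodesics project into a union $Z\subset M$ of $O(S/\ell)$ balls of radius $O(\ell)$. The $\ell$-neighborhood $Z'$ of $Z$ has measure $O(S\ell^{d-1})$.

Let $s_0$ be a fixed number smaller than the injectivity radius. Let $\pi:SM\to M$ be the projection of the unit tangent bundle of $g_a$, and put
\[
Y=\{v\in SM:\pi\phi_sv\in Z'\text{ for }0\le s\le s_0\}.
\]
The map $(v,s)\mapsto(\pi v,\pi\phi_sv)$ is injective with Jacobian $\approx1$ for $s_0/2\le s\le s_0$. It sends $Y\times[s_0/2,s_0]$ into $Z'\times Z'$. Thus $|Y|\lesssim S^2\ell^{2d-2}$.

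Call $v$ \emph{marked} if $\pi\phi_sv\in Z$ for $0\le s\le2s_0$. For a marked $v$, the $c\ell$-neighborhood of $\{\phi_sv:0\le s\le s_0\}$ lies in $Y$ and has measure $\gtrsim\ell^{2d-2}$. A maximal disjoint family of these tubes therefore comes from vectors $v_1,\dots,v_J$ with $J\lesssim S^2$. Every marked vector is within $O(\ell)$ of $\phi_sv_i$ for some $i$ and some $|s|\le s_0$. For a time $\tau_0=c\log(1/\ell)$, the corresponding geodesics on $\tM$ stay within distance $O(1)$ of each other.

Now cut an allowed geodesic into $O(1+\tau/\tau_0)$ pieces of length at most $\tau_0$. The initial vector of each piece is marked, unless it is within $2s_0$ of the end. Suppose that the initial point of a piece is known up to distance $O(1)$. Then the whole piece is determined up to distance $O(1)$ by one of $O(J)$ lifts of the $v_i$, and this distance does not grow from one piece to the next. Finally, there are $O(\tau)$ points $\gamma x$ near the last piece. This gives the stated bound.
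\end{proof}

\section{Strichartz Estimates for Random Metrics}

We now prove Theorem~\ref{thm2}. The exponents determine $q_*$ and $\e_1$. We choose $\e$ as in Proposition~\ref{long}, and then $k_0$ large in terms of $\e$ and $k_1$. Let $\la$ be a large power of two, and let $a^\la$ be the part of the series \eqref{random} with $2^n\le\La$. Then $a^\la$ is tame and, for a constant $D_0$ which is as large as we wish,
\begin{equation}\label{trunc}
\|a_X-a^\la\|_{C^{k_1}}\lesssim\La^{k_1-k_0}\le\la^{-D_0}.
\end{equation}
Put $\ell=2^{-n(\la)}$. Since $h_{n(\la)}\ge\la^{-1/2}$, we have $\ell^{-1}\lesssim\la^{1/(2k_0)}$, and so $\ell\ge\La^{-1}$.

Let $\Omega_\kappa$ be the event that $g_X$ satisfies \eqref{mix}. By Liverani's theorem, every $X$ belongs to $\Omega_\kappa$ for some $\kappa\in\{1,\frac12,\frac13,\dots\}$. Fix $\kappa$, and let $\delta$ be given by Proposition~\ref{long}. Let $\mathcal S$ be the set of smooth functions which are within $\la^{-1}$ in $C^{k_1}$ of some $a_{X'}$, $X'\in\Omega_\kappa$, and whose propagator violates \eqref{longest}.

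Take $\omega$ as in Section 6, independent of $X$. Passing from $a^\la$ to $(a^\la)_\omega$ shifts each $X_{n(\la),j}$ by $\la^{-1}h_{n(\la)}^{-1}\omega_j$. For $\omega\in\cQ$, this changes their joint law by $O(m\la^{-1/2}\La^{d+1})\le\la^{-1/4}$ in total variation. Therefore
\[
\mathbb P(a^\la\in\mathcal S)\le\mathbb P\big((a^\la)_\omega\in\mathcal S,\ \omega\in\cQ\big)+2\la^{-1/4}.
\]
Condition on $X$. If $(a^\la)_\omega\in\mathcal S$ for some $\omega\in\cQ$, then $a^\la$ is $\kappa$-regular. So by Proposition~\ref{long} the probability on the right is at most $\la^{-1}$.

We apply the Borel--Cantelli lemma and recall \eqref{trunc}. For almost every $X\in\Omega_\kappa$, the function $a^\la$ satisfies \eqref{longest} for all large dyadic $\la$. Together with Proposition~\ref{short}, this gives \eqref{kernel} for $1\le t\le2^{\delta n(\la)}$. Proposition~\ref{crit} now yields \eqref{main} for $a^\la$, with the cutoff $\tb^2$.

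It remains to replace $a^\la$ by $a_X$. For $|t|\le1$ write
\[
e^{it\cL_a}\tb^2(P_a/\la)=(1-\cL_a)^{-d}\,G(\cL_a)\,(1-\cL_a)^{-d}.
\]
The outer factors map $L^1\to L^2$ and $L^2\to L^\infty$, and they are Lipschitz in $a\in C^{k_1}$ by elliptic regularity. The function $G$ is supported in an interval of length $O(\la^2)$ and has $C^3$ norm $O(\la^{4d})$. By the Helffer--Sj\"ostrand formula and the resolvent identity, $G(\cL_a)$ is Lipschitz in $a\in C^2$, as an operator on $L^2$, with constant $\la^{C_d}$. By \eqref{trunc}, the kernels for $a_X$ and $a^\la$ thus differ by $O(1)$, which is harmless in \eqref{main}.

Composing with $\beta(P_{a_X}/\la')$ for $\la/2\le\la'\le\la$, and decreasing $\delta$, we obtain Theorem~\ref{thm2} for all large frequencies.

\begin{proof}[Proof of Corollary~\ref{cor}]
In case (i) we have $2^{n(\la)}\approx\la^{1/(2k+2)}$, so the assertion follows from Theorem~\ref{thm2}.

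For (ii), we may assume $T(\la)\ge2$. Take $h_n=c2^{-nk(n)}$, with $k(n)$ nondecreasing, at least three, and tending to infinity so slowly that
\[
k(\lceil\log_2\la\rceil)=o\big(\log\la/\log T(\la)\big).
\]
Then $a_X$ is smooth, and $a_X\to1$ in $C^\infty$ as $c\to0$. Also $n(\la)/\log T(\la)\to\infty$, so $T(\la)\le2^{\delta n(\la)}$ for every $\delta>0$ and large $\la$.

The hypothesis $h_n=O(2^{-k_0n})$ now holds for every $k_0$. The exceptional null set in the proof above depends only on $\e_1$, which we let tend to zero along a sequence. This gives \eqref{main} for all exponents at once. Finally, summing \eqref{kernel} over $\nu$ and using \eqref{Anu} bounds the left side of \eqref{disp} by $O(\la^{d/2+d\e_1})$, and $\e_1$ is arbitrarily small.
\end{proof}

\end{document}
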